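\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Len}{\mathscr{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tight}[1]{\xrightarrow{\,#1\,}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{rigcor}{Rigidity Corollary}

\begin{document}

\title{Marked length spectrum, Liouville measure and volume\\ for locally CAT($-1$) complexes}
\author{Claude}
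\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the marked length spectrum determines the dimension, the Liouville measure and the volume of a compact, geodesically complete, locally CAT($-1$) complex made of Riemannian cells with totally geodesic faces. The dimension, the pinching and the branching are arbitrary, and the spaces being compared need not be homeomorphic. As an application, negatively curved locally symmetric spaces of dimension at least three are marked length spectrum rigid among all such complexes.
\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of Otal and Croke says that a closed negatively curved surface is determined by the lengths of its closed geodesics, provided each length is labelled by its free homotopy class (\cite{Ota90,Cro90}). The same is conjectured in every dimension \cite{BK85}, and the question makes equally good sense for compact, geodesically complete, locally CAT($-1$) spaces (see \cite{CL19}).

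In the known global rigidity proofs, a main step is to recover the Liouville measure, or at least the volume, from the lengths. For surfaces this is possible because the cross-ratio on the circle at infinity is itself the Liouville current. For manifolds of higher dimension, the difficulty is that the lengths directly provide only a H\"older conjugacy of geodesic flows. Croke and Kleiner proved that $C^1$ conjugacies preserve volume \cite{CK94}. Hamenst\"adt proved equality of volumes when one of the two Anosov splittings is $C^1$, and deduced the rigidity of locally symmetric spaces \cite{Ham99}. See \cite{GRH26} for recent work under related regularity assumptions, and \cite{GL19} for nearby metrics.

For singular spaces, the closest results are two-dimensional. Constantine and Lafont showed that the lengths determine the area of a quotient of a Fuchsian building \cite{CL19}, and Wu proved rigidity for surface amalgams \cite{Wu23}. Constantine, Shrestha and Wu \cite{CSW24} used sub-actions to extend the volume rigidity theorem of Croke and Dairbekov \cite{CD04} to such spaces. These arguments rest on an intersection pairing for geodesic currents, as does the recent work of Cossarini and Sabourau on Anosov surfaces \cite{CS26}. No such pairing is available for a general complex, even in dimension two.

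\subsection{Statement of results}

In this paper we recover the Liouville measure and the volume for the following class of spaces.

\begin{definition}\label{def:complex}
A \emph{cell} is a compact, connected, smooth Riemannian manifold with corners whose faces are totally geodesic. A \emph{Riemannian complex} is a connected union of finitely many cells, such that each face of a cell is again a cell, with the induced metric, and any two cells meet in a union of common faces. It carries the induced length metric. We call it \emph{negatively curved} if it is locally CAT($-1$) and every local geodesic extends to all of $\R$. If $n$ is its dimension, its \emph{volume} is the sum of the volumes of its $n$-cells.
\end{definition}

Examples include closed manifolds of curvature at most $-1$, surface amalgams and their higher dimensional analogues, compact quotients of hyperbolic buildings, and all finite, geodesically complete, locally CAT($-1$) piecewise hyperbolic complexes. The curvature may vary inside the cells, and maximal cells may have different dimensions. Any negative upper curvature bound can be made equal to $-1$ by rescaling.

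The \emph{marked length spectrum} $\Len_M:\pi_1(M)\to\R$ records the length of the closed geodesic in each free homotopy class. The \emph{Liouville measure}, introduced in this setting by Ballmann and Brin \cite{BB95}, is a flow-invariant measure on the space $GM$ of geodesics. It is obtained by taking a unit vector in a top-dimensional cell and continuing it at random whenever its geodesic branches (\S\ref{sec:liouville}). We do not normalize its mass.

\begin{mainthm}
Let $M$ and $N$ be negatively curved Riemannian complexes, and suppose that an isomorphism $\pi_1(M)\to\pi_1(N)$ identifies $\Len_M$ with $\Len_N$. Then:
\begin{enumerate}
\item $\dim M=\dim N$;
\item there is a time-preserving conjugacy of geodesic flows $GM\to GN$, compatible with this isomorphism, which carries Liouville measure to Liouville measure;
\item $\Vol(M)=\Vol(N)$.
\end{enumerate}
\end{mainthm}

In particular, the two spaces have the same Liouville current and the same Liouville entropy. The theorem does not assert that they are isometric, and we do not settle the rigidity conjecture in general. In one case, the barycenter method of Besson, Courtois and Gallot \cite{BCG95} supplies the remaining step.

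\begin{rigcor}
In the setting of the Main Theorem, suppose that $M$ is a closed locally symmetric space of dimension at least three. Then the isomorphism of fundamental groups is induced by an isometry.
\end{rigcor}

For smooth $N$ this is Hamenst\"adt's theorem. For real hyperbolic $M$ whose curvature equals the upper curvature bound of $N$, it follows from Bourdon's work \cite{Bou96}.

The results of \cite{CD04,CL19,CSW24} also turn an inequality of marked length spectra into an inequality of volumes. This part of the theory does not extend to general complexes: in Proposition~\ref{prop:example} we construct $2$-complexes with $\Len_M\le\Len_N$ and $\Vol(M)/\Vol(N)$ arbitrarily large.

\subsection{An outline of the paper}

Section~\ref{sec:prelim} describes the local geometry of Riemannian complexes. Following Otal \cite{Ota92} and Biswas \cite{Bis15,Bis17}, it then constructs the conjugacy and a distance $D$ between points of the two universal covers.

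In Section~\ref{sec:sections} we estimate the cross-ratio of two geodesics which cross a small Poincar\'e section. The estimate holds in cells of every dimension.

In Section~\ref{sec:tight} we show that the geodesics through a point of one space meet the sections of the other in Lipschitz graphs. The idea is Minty's parametrization of monotone sets \cite{Min62}, used for transport plans by McCann, Pass and Warren \cite{MPW12}. We deduce that the dimensions agree, and that almost every geodesic eventually realizes $D$.

Section~\ref{sec:main} completes the proof of the Main Theorem. The function $D$ generates a measure-preserving relation between the two unit tangent bundles. Because of branching, this relation is many-to-many, so it does not by itself compare volumes. To control the multiplicities, we observe that the incidence matrix of the branching flow is invertible, and that the Ballmann--Brin probabilities are entries of its inverse. A von Neumann rank argument then shows that the probabilities of the two spaces match.

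Section~\ref{sec:rigidity} contains the proof of the Rigidity Corollary and the example.

\section{Preliminaries}\label{sec:prelim}

Write $M=X/\Gamma$ and $N=Y/\Gamma$, where $X$ and $Y$ are the universal covers. They are proper CAT($-1$) spaces; we refer to \cite{BH99,Bou95} for their standard properties. Graphs are marked length spectrum rigid \cite{CM87}, so we assume that at least one of the spaces has dimension at least two. Then $\Gamma$ is a non-elementary hyperbolic group.

\subsection{Geodesics in Riemannian complexes}

The interiors of the cells, which we call \emph{open cells}, partition $X$. Let $x$ lie in an open cell $\sigma$. Since faces are totally geodesic, normal coordinates at $x$ identify each cell $\tau\ni x$, near $x$, with a convex cone containing the subspace $T_x\sigma$. These coordinates agree on common faces. The radial functions therefore fit together to a $1$-Lipschitz function, so short radial segments are geodesics of $X$. The tangent cone of $X$ at $x$ is the union of these convex cones. With $n=\dim X$, we obtain the following facts.

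\begin{itemize}
\item[(G1)] Every geodesic is a locally finite concatenation of Riemannian geodesics of open cells.
\item[(G2)] For $v\in T_x\sigma$ and $u$ pointing into $\tau$, the angle between $v$ and $u$ is the same in $X$ as in $\tau$. Indeed, the angles from $u$ to $v$ and to $-v$ cannot be larger in $X$ than in $\tau$, and their sum is at least $\pi$. In particular, a geodesic tangent to $\sigma$ follows $\sigma$ until it reaches $\partial\sigma$.
\item[(G3)] A geodesic arriving from an $n$-cell at an open $(n-1)$-cell does so transversally. Let $q$ be the number of adjacent $n$-cells. The geodesic has exactly one continuation into each of the other $q-1$, namely the one with the same tangential velocity. Since geodesics extend, $q\ge2$.
\end{itemize}

Let $X^\circ$ be the union of the open $n$-cells. It is open in $X$ and has sectional curvature at most $-1$. Let $SX$ be the unit tangent bundle of $X^\circ$, with its Riemannian Liouville measure $\lambda$. Thus
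\begin{equation}\label{eq:mass}
\lambda(SX/\Gamma)=\Vol(S^{n-1})\Vol(M).
\end{equation}
We use the same notation for $Y$, and set $S=SX\sqcup SY$.

\subsection{Billiard paths and the Liouville measure}\label{sec:liouville}

A \emph{billiard path} follows geodesics in $X^\circ$. At a \emph{collision} with an open $(n-1)$-cell, it keeps its tangential velocity and enters any of the $q$ adjacent $n$-cells, possibly the one it came from. In the last case we say that it is reflected.

\begin{lemma}\label{lem:generic}
There is a $\Gamma$-invariant, conull Borel set of \emph{generic} vectors in $SX$ with the following properties. Billiard paths through a generic vector extend to all of $\R$, avoid the $(n-2)$-skeleton, and have generic velocities between collisions. Only finitely many billiard paths of a given length begin or end with a given generic vector.
\end{lemma}

\begin{proof}
First, collisions cannot accumulate (compare \cite{BFK98}). Suppose they accumulate as $t\uparrow t_0$, and let $\rho(t)$ be the distance to the limit point. Near that point the radial vector field is tangent to all faces, so $f=\rho^2/2$ is $C^1$ across collisions. Between collisions $f''\ge1$, and $f,f'\to0$ as $t\to t_0$. Hence $\rho(t)\ge t_0-t$. The end of the path is then a geodesic, contradicting (G1).

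Call two maximal oriented geodesic segments of $X^\circ$ adjacent if they have a common endpoint in an open $(n-1)$-cell, with the same tangential velocity there. Discard all segments with an endpoint in the $(n-2)$-skeleton. Their velocities form a countable union of smooth images of manifolds of dimension at most $2n-2$, hence a null set. Also discard every segment joined to one of these by a finite chain of adjacencies. Adjacency is given by countably many local diffeomorphisms between transversals to the flow, so the discarded set is still null. The remaining vectors are the generic ones. The finiteness statement follows from K\"onig's lemma.
\end{proof}

For generic $v$, let $\mathbb P_v$ be the probability measure on geodesics with velocity $v$ at time $0$ which, in both time directions, chooses independently and uniformly among the $q-1$ continuations at each collision. The \emph{Liouville measure} is $m_X=\int\mathbb P_v\,d\lambda(v)$. The total mass of its quotient by $\Gamma$ is \eqref{eq:mass}.

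Following billiard paths for a fixed time along a fixed itinerary preserves $\lambda$, exactly as for an ordinary billiard. Also, the probability $\prod(q-1)^{-1}$ of a geodesic segment is the same from either end. It follows that $m_X$ is flow-invariant \cite{BB95}.

\subsection{Busemann functions and the conjugacy}

Identify the boundaries of $X$ and $Y$ with $\partial=\partial\Gamma$. For $\xi\in\partial$, let $b_\xi$ be the Busemann function on $X$ which vanishes at a base point $o$ and decreases towards $\xi$. For $\eta\ne\xi$, put
\[
\delta(\eta,\xi)=\min\,(b_\eta+b_\xi)=-2(\eta|\xi)_o ,
\]
where $(\cdot|\cdot)_o$ is the Gromov product. The minimum is attained exactly on the geodesic from $\eta$ to $\xi$. Set $\delta(\xi,\xi)=-\infty$, and make the same definitions in $Y$.

\begin{lemma}[cf.\ \cite{Ota92,Bis15}]\label{lem:normalize}
After adding constants, continuous in $\xi$, to the Busemann functions of $Y$, the two spaces have the same function $\delta$. For $z,z'\in X\sqcup Y$, the difference $b_\xi(z)-b_\xi(z')$ is then invariant under the action of $\Gamma$ on $(\xi,z,z')$.
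\end{lemma}

\begin{proof}
If $g\in\Gamma$ has attracting and repelling points $g^\pm$, then $\Len(g)=d(o,go)-2(g^{-1}o|g^+)_o$. Gromov products extend continuously to the boundary. So, for $g$ and $h$ with distinct fixed points,
\[
\Len(g^kh^k)-\Len(g^k)-\Len(h^k)\longrightarrow
\delta(g^-,h^+)+\delta(h^-,g^+)-\delta(g^-,g^+)-\delta(h^-,h^+).
\]
Pairs of fixed points are dense in $\partial\times\partial$. Hence $f=\delta_X-\delta_Y$ satisfies $f(\eta,\xi)+f(\eta',\xi')=f(\eta,\xi')+f(\eta',\xi)$. Consequently
\[
u(\xi)=\tfrac12\big(f(\xi,\eta)+f(\xi,\zeta)-f(\eta,\zeta)\big)
\]
does not depend on $\eta$ and $\zeta$, and $f(\eta,\xi)=u(\eta)+u(\xi)$. Add $u(\xi)$ to $b_\xi$ on $Y$.

Fix $g\in\Gamma$. The function $b_{g\xi}(gz)-b_\xi(z)$ is constant on $X$ and constant on $Y$. Since the two functions $\delta$ agree, the difference $k(\xi)$ of these constants satisfies $k(\xi)+k(\eta)=0$ whenever $\xi\ne\eta$. Thus $k=0$.
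\end{proof}

\begin{definition}
A \emph{line} is a pair $\gamma=(\gamma_X,\gamma_Y)$ of complete unit-speed geodesics in $X$ and $Y$ with the same endpoints $\gamma^\pm$, such that $b_{\gamma^+}(\gamma_X(t))=b_{\gamma^+}(\gamma_Y(t))$ for all $t$. The space of lines is denoted by $\G$.
\end{definition}

By Lemma~\ref{lem:normalize}, the same identity then holds for $b_{\gamma^-}$, so the reverse of a line is a line. A geodesic is determined, continuously, by its endpoints and the value of $b_{\gamma^+}$ at time $0$. Thus $\gamma_X\mapsto\gamma_Y$ is an equivariant, time-preserving homeomorphism. This is the conjugacy in the Main Theorem. We regard $m_X$ and $m_Y$ as measures on $\G$. The points and velocities of a line are those of either of its components.

\subsection{Tight lines}

For $z,z'\in X\sqcup Y$, define
\[
D(z,z')=\max_{\xi\in\partial}\big(b_\xi(z)-b_\xi(z')\big).
\]
This function is $\Gamma$-invariant and satisfies the triangle inequality. Since geodesics extend, it restricts to the distance on each of $X$ and $Y$. It is Biswas's distance between the visual metrics of $z$ and $z'$ \cite{Bis15}.

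If a line passes through $z$, and through $z'$ a time $t$ later, then $D(z,z')\ge t$. We call the line \emph{tight from $z$ to $z'$} if equality holds. By the triangle inequality, tightness persists when $z$ is moved backward or $z'$ is moved forward along the line.

\begin{lemma}[cf.\ \cite{Bis15,Bis17}]\label{lem:max}
The function $D$ is symmetric. A line from $\eta$ to $\xi$ is tight from $z$ to $z'$ in each of the following cases:
\begin{enumerate}
\item it passes through $z$, and $b_\xi(z)-b_\xi(z')=D(z,z')$;
\item it passes through $z'$, and $b_\eta(z')-b_\eta(z)=D(z,z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case,
\[
D(z',z)\ge b_\eta(z')-b_\eta(z)\ge\big(\delta(\eta,\xi)-b_\xi(z')\big)-\big(\delta(\eta,\xi)-b_\xi(z)\big)=D(z,z').
\]
Such a line exists for every $z,z'$, because geodesics extend. Hence $D$ is symmetric and both inequalities are equalities. The second equality says that the line passes through $z'$. It does so a time $b_\xi(z)-b_\xi(z')$ after $z$. The other case follows by reversing time.
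\end{proof}

For $a\in S$, let $\partial^+(a)$ and $\partial^-(a)$ be the sets of forward and backward endpoints of geodesics with velocity $a$. Every geodesic from $\partial^-(a)$ to $\partial^+(a)$ has $a$ as a velocity. For $a,b\in S$, write $a\tight{t}b$ if some line has velocity $a$ at time $0$ and velocity $b$ at time $t$, and is tight between their base points. If $a$ and $b$ belong to the same space and $t\ge0$, tightness is automatic.

\begin{lemma}\label{lem:compose}
If $a\tight{s}b\tight{t}c$, then $a\tight{s+t}c$. Moreover, every line with velocity $a$ at time $0$ and velocity $c$ at time $s+t$ has velocity $b$ at time $s$.
\end{lemma}

\begin{proof}
Start with a line witnessing $a\tight{s}b$. By Lemma~\ref{lem:max}(1), we may replace its backward endpoint by any point of $\partial^-(a)$. The two velocities do not change, since both point to the same forward endpoint as before. By Lemma~\ref{lem:max}(2), we may then replace the forward endpoint by any point of $\partial^+(b)$. So every line from $\partial^-(a)$ to $\partial^+(b)$, suitably parametrized, is a witness. In particular, $\partial^-(a)\subset\partial^-(b)$ and $\partial^+(b)\subset\partial^+(a)$. The same holds for $b$ and $c$. Hence every line from $\partial^-(a)$ to $\partial^+(c)$ witnesses both relations.
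\end{proof}

\begin{definition}
A vector $w\in SY$ is \emph{$t$-tight} if every line with $\dot\gamma_Y(0)=w$ is tight from $\gamma_Y(0)$ to $\gamma_X(t)$. For vectors of $SX$, exchange the roles of $X$ and $Y$.
\end{definition}

A $t$-tight vector is $t'$-tight for every $t'\ge t$.

\section{Poincar\'e sections and cross-ratio estimates}\label{sec:sections}

For lines $\gamma_i$ from $\eta_i$ to $\xi_i$, consider the cross-ratio
\[
c(\gamma_1,\gamma_2)=\delta(\eta_1,\xi_1)+\delta(\eta_2,\xi_2)-\delta(\eta_1,\xi_2)-\delta(\eta_2,\xi_1).
\]
It can be computed in either space, with any normalization of the Busemann functions. We will bound it from below in $Y$ and from above in $X$.

\subsection{Lines through a common point}

\begin{lemma}\label{lem:point}
\begin{enumerate}
\item For each $y\in Y^\circ$ there is $\kappa>0$ such that lines through $y$ with velocities $w_1,w_2$ satisfy $c(\gamma_1,\gamma_2)\ge\kappa|w_1-w_2|^2$.
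\item If two lines pass through a point $x\in X$, and their backward directions there make an angle $\theta\le\pi/2$, then $c(\gamma_1,\gamma_2)\le\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize the Busemann functions at the common point. Then $c=-\delta(\eta_1,\xi_2)-\delta(\eta_2,\xi_1)$.

For (1), fix a small $\rho>0$. We have
\[
b_{\eta_1}+b_{\xi_2}\le d\big(\exp_y(-\rho w_1),\cdot\big)+d\big(\exp_y(\rho w_2),\cdot\big)-2\rho .
\]
The right side vanishes at $y$ and has gradient $w_1-w_2$ there. Its Hessian is bounded on $B(y,\rho/2)$, uniformly in $w_1,w_2$. So its minimum is at most $-\frac\kappa2|w_1-w_2|^2$ for some $\kappa>0$. The other term is treated in the same way.

For (2), the angles $\angle_x(\eta_1,\xi_2)$ and $\angle_x(\eta_2,\xi_1)$ are at least $\pi-\theta$. Comparison with the hyperbolic plane gives $e^{-(\eta|\xi)_x}\ge\sin\frac12\angle_x(\eta,\xi)$. Hence $c\le-4\log\cos(\theta/2)\le\theta^2$.
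\end{proof}

\subsection{Lines through a common section}

Let $\sigma$ be an open cell of $X$, of any dimension $k\ge1$, and let $v_0\in T_{x_0}\sigma$ be a unit vector. Use normal coordinates at $x_0$, and set $H=v_0^\perp\subset T_{x_0}\sigma$. For small $h,u\in H$, let $v(h,u)$ be the unit vector at the point $h$ whose coordinates are a positive multiple of $v_0+u$. The set
\[
\Sigma=\{v(h,u):|h|,|u|<\epsilon\}
\]
is a Poincar\'e section for the geodesic flow of $\sigma$. A line \emph{crosses $\Sigma$ at $(h,u)$} if $v(h,u)$ is one of its velocities.

\begin{proposition}\label{prop:section}
If $\epsilon$ is small enough, then any two lines crossing $\Sigma$ at $(h_1,u_1)$ and $(h_2,u_2)$ satisfy
\[
c(\gamma_1,\gamma_2)\le20\,|u_1-u_2|^2-\tfrac1{10}|h_1-h_2|^2 .
\]
\end{proposition}

\begin{proof}
We first choose a small $r>0$, and then $\epsilon\le r$. Implied constants depend only on the finitely many cells containing $x_0$.

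Work in normal coordinates in one such cell $\tau$. Let $p(h,u)$ be the covector of $\tau$ dual to $v(h,u)$, and write $p_i=p(h_i,u_i)$. At $(0,0)$ the derivative of $p$ in $h$ vanishes, and its derivative in $u$ is isometric. Therefore
\begin{equation}\label{eq:P}
|p_1-p_2|\le P:=2|u_1-u_2|+Cr|h_1-h_2| .
\end{equation}

Let $z\in\tau$ satisfy $|z|\le r$ and $\langle z,v_0\rangle=0$. Put $s=d(h_i,z)$, and let $\theta$ be the angle at $h_i$ between $v(h_i,u_i)$ and the direction of $z$. By (G2), this is the Riemannian angle in $\tau$. The Christoffel symbols are $O(r)$, so $\exp_{h_i}^{-1}z=z-h_i+O(r|z-h_i|^2)$. Thus
\[
s=(1+O(r))|z-h_i|,\qquad s\cos\theta=p_i(z-h_i)+O(rs^2),\qquad \cos\theta=O(r).
\]
The CAT($-1$) law of cosines, with one vertex sent to $\xi_i$, gives
\[
b_{\xi_i}(z)-b_{\xi_i}(h_i)\ge\log(\cosh s-\sinh s\cos\theta)=-s\cos\theta+\tfrac12s^2\sin^2\theta+O(s^3).
\]
The same holds for $\eta_i$, with $\pi-\theta$ in place of $\theta$. So, for small $r$,
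\begin{equation}\label{eq:lower}
\begin{aligned}
b_{\xi_i}(z)-b_{\xi_i}(h_i)&\ge-p_i(z-h_i)+\tfrac25|z-h_i|^2,\\
b_{\eta_i}(z)-b_{\eta_i}(h_i)&\ge\phantom{-}p_i(z-h_i)+\tfrac25|z-h_i|^2 .
\end{aligned}
\end{equation}

As $\epsilon\to0$, any limit of lines crossing $\Sigma$ contains the segment $\{tv_0:|t|\le r\}$, by (G2). Hence so does any limit of the geodesics from $\eta_1$ to $\xi_2$. The function $\langle\cdot,v_0\rangle$ is continuous on a neighborhood of $x_0$ in $X$, and changes sign along that segment. So for small $\epsilon$, the geodesic from $\eta_1$ to $\xi_2$ contains a point $z$ as above. Likewise, the geodesic from $\eta_2$ to $\xi_1$ contains such a point $z'$, possibly in a different cell. Then
\begin{align*}
-c(\gamma_1,\gamma_2)={}&\big[b_{\eta_1}(z)-b_{\eta_1}(h_1)\big]+\big[b_{\xi_2}(z)-b_{\xi_2}(h_2)\big]\\
&+\big[b_{\eta_2}(z')-b_{\eta_2}(h_2)\big]+\big[b_{\xi_1}(z')-b_{\xi_1}(h_1)\big].
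\end{align*}
Apply \eqref{eq:lower}. The linear terms from the two rows are
\[
(p_1-p_2)(z-h_1)+p_2(h_2-h_1)\quad\text{and}\quad-(p_1-p_2)(z'-h_1)-p_2(h_2-h_1).
\]
Since $h_2-h_1$ is tangent to $\sigma$, the number $p_2(h_2-h_1)$ does not depend on the cell, and it cancels. What remains of the first row is at least
\[
-P|z-h_1|+\tfrac25|z-h_1|^2+\tfrac25|z-h_2|^2\ge-\tfrac54P^2+\tfrac1{10}|h_1-h_2|^2,
\]
and the same bound holds for the second. Hence $c\le\frac52P^2-\frac15|h_1-h_2|^2$. By \eqref{eq:P}, this gives the claim once $5C^2r^2\le\frac1{10}$.
\end{proof}

We fix countably many sections satisfying Proposition~\ref{prop:section} whose flow boxes cover the unit tangent bundles of all open cells of $X$. By (G1), every line crosses one of them.

\section{Almost every vector is tight}\label{sec:tight}

\subsection{Regular directions and dimension}

Suppose that $n=\dim Y\ge\dim X$. Fix $y\in Y^\circ$, and consider the compact set of lines with $\gamma_Y(0)=y$. If two of them have velocities $w_1,w_2$ at $y$ and cross a section $\Sigma$ at $(h_1,u_1)$ and $(h_2,u_2)$, then Lemma~\ref{lem:point}(1) and Proposition~\ref{prop:section} give
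\begin{equation}\label{eq:graph}
\kappa|w_1-w_2|^2+\tfrac1{10}|h_1-h_2|^2\le20\,|u_1-u_2|^2 .
\end{equation}
So, among these lines, $u$ determines $h$ and $w$, and both are Lipschitz functions of $u$. Extend the second function to a Lipschitz map $W_\Sigma:H\to T_yY$.

If $\dim H<n-1$, the image of $W_\Sigma$ has zero $(n-1)$-dimensional measure. If $\dim H=n-1$, Rademacher's theorem and the area formula \cite{EG92} give the same conclusion for the image of the set where $W_\Sigma$ does not have an injective derivative. Call a unit vector $w\in T_yY$ \emph{regular} if it avoids these null sets for all of our sections. Almost every $w$ is regular.

If a line with regular velocity $w$ at $y$ crosses $\Sigma$ at $(h_*,u_*)$, then $\Sigma$ belongs to an $n$-cell, and
\begin{equation}\label{eq:colip}
|u-u_*|\le C\,|W_\Sigma(u)-w|\qquad\text{for all $u$ near $u_*$.}
\end{equation}
In particular, $X$ has an $n$-cell. This proves the first part of the Main Theorem.

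\begin{corollary}\label{cor:dim}
$\dim X=\dim Y$.
\end{corollary}

From now on, every statement also holds with $X$ and $Y$ exchanged.

\begin{lemma}\label{lem:finite}
Let $w$ be regular. For all but countably many $t\in\R$, every line with $\dot\gamma_Y(0)=w$ satisfies $\gamma_X(t)\in X^\circ$, and these lines have only finitely many velocities $\dot\gamma_X(t)$.
\end{lemma}

\begin{proof}
Suppose two such lines $\gamma_1,\gamma_2$ have the same velocity at a point $x\in X^\circ$, at times $t_1$ and $t_2$. The line from $\eta_1$ to $\xi_2$ then passes through both $y$ and $x$. Therefore
\[
t_1=b_{\eta_1}(x)-b_{\eta_1}(y)=b_{\xi_2}(y)-b_{\xi_2}(x)=t_2 .
\]
By \eqref{eq:graph} and \eqref{eq:colip}, the points at which our lines cross a given section are isolated. So these lines use only countably many maximal segments of $X^\circ$, each with a well-defined time parametrization. They contain no segment of a lower-dimensional cell. By (G1), any time spent outside $X^\circ$ is thus an endpoint of one of these countably many segments.

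Fix any other time $t$, and take a convergent sequence $\gamma_j\to\gamma$ of our lines. The maximal segment containing $\gamma_X(t)$ crosses some section. For large $j$, the line $\gamma_j$ crosses it nearby, hence at the same point and the same time. Thus $\dot\gamma_{j,X}(t)=\dot\gamma_X(t)$. Finiteness follows by compactness.
\end{proof}

\subsection{Tightness}

\begin{proposition}\label{prop:tight}
A vector $w\in SY$ which is both regular and generic is $t$-tight for some $t$.
\end{proposition}

\begin{proof}
Let $y$ be the base point of $w$, and suppose the conclusion fails. Then there are times $t_j\to\infty$ and lines $\gamma_j$ with velocity $w$ at time $0$ such that $x_j=\gamma_{j,X}(t_j)$ satisfies $D(y,x_j)>t_j$. We may assume that $\gamma_j\to\gamma$, so that $x_j\to\gamma^+$.

Choose $\xi_j$ with $b_{\xi_j}(y)-b_{\xi_j}(x_j)=D(y,x_j)$, and let $w_j$ be the direction of $\xi_j$ at $y$. By Lemma~\ref{lem:max}, for every $\eta\in\partial^-(w_j)$ the line from $\eta$ to $\xi_j$ is tight from $y$ to $x_j$. This has two consequences.

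First, $w_j\ne w$. Otherwise we could take $\eta=\gamma_j^-$ and obtain $D(y,x_j)=b_\eta(x_j)-b_\eta(y)=t_j$.

Second, $x_j$ lies on a ray to $\xi_j$ which starts in a fixed compact subset of $X$. Hence $\xi_j\to\gamma^+$ and $w_j\to w$.

Since $w$ is generic, $\gamma_Y$ leaves $Y^\circ$ only at transverse collisions with open $(n-1)$-cells. We can therefore extend $w_j$ backward along the itinerary of $\gamma_Y$ for a time tending to infinity. This gives points $\eta_j\in\partial^-(w_j)$ with $\eta_j\to\gamma^-$. Let $\gamma_j'$ be the line from $\eta_j$ to $\xi_j$ which is at $y$ at time $0$. Then $\gamma_j'\to\gamma$, and both $\gamma_j$ and $\gamma_j'$ pass through $y$ and through $x_j$.

Let $\gamma$ cross a section $\Sigma$ at $(h_*,u_*)$. This section belongs to an open $n$-cell, so for large $j$ both $\gamma_j$ and $\gamma_j'$ cross it nearby. By \eqref{eq:graph} and \eqref{eq:colip}, the line $\gamma_j$ crosses at $(h_*,u_*)$ itself, while $\gamma_j'$ crosses at some $(h_j,u_j)$ with
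\[
|h_j-h_*|\le C'|w_j-w| .
\]
The angle $\theta_j$ between the backward directions of the two lines at $x_j$ is $\angle_{x_j}(h_*,h_j)$. Since $d(x_j,h_*)\to\infty$, comparison with a Euclidean triangle gives $\theta_j=o(|w_j-w|)$. But the two parts of Lemma~\ref{lem:point} give
\[
\kappa|w_j-w|^2\le c(\gamma_j,\gamma_j')\le\theta_j^2 .
\]
This contradicts $w_j\neq w$.
\end{proof}

The conclusions of Lemma~\ref{lem:finite} and Proposition~\ref{prop:tight} are Borel conditions on $(w,t)$ and on $w$. Indeed, the conditions that $w$ is not $t$-tight, that some line is outside $X^\circ$ at time $t$, and that at least $k$ velocities occur, each define the projection of a $\sigma$-compact set. So Fubini's theorem applies.

\begin{corollary}\label{cor:ae}
Almost every vector of $S$ is $t$-tight for some $t$. For almost every $t\in\R$, the conclusion of Lemma~\ref{lem:finite} at time $t$ holds for almost every vector of $S$.
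\end{corollary}

\section{Proof of the Main Theorem}\label{sec:main}

Call a $\Gamma$-invariant Borel relation $\mathcal R\subset S\times S$ \emph{measure-preserving} if almost all of its rows and columns are countable, and
\begin{equation}\label{eq:transport}
\int\sum_b f(a,b)\,d\lambda(a)=\int\sum_a f(a,b)\,d\lambda(b)
\end{equation}
for every Borel function $f\ge0$ supported on $\mathcal R$. If $f$ is $\Gamma$-invariant, then \eqref{eq:transport} also holds with both integrals taken over $S/\Gamma$. To see this, take a fundamental domain $S_0$, apply \eqref{eq:transport} on $S_0\times gS_0$, and sum over $g\in\Gamma$.

We will use the following standard facts (see \cite{FM77}). Given countably many such relations, one can discard an invariant null set so that what remains is closed under all of them. By the Lusin--Novikov theorem, each is then a countable union of graphs of $\lambda$-preserving partial bijections. Hence subrelations, countable unions and compositions of measure-preserving relations are measure-preserving. We discard such null sets without further comment.

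The Main Theorem is a consequence of the next proposition.

\begin{proposition}\label{prop:main}
For almost every $t>0$, the relation $w\tight{t}v$ between $SY$ and $SX$ is measure-preserving, and almost every related pair satisfies
\begin{equation}\label{eq:prob}
\mathbb P_w\big(\dot\gamma_X(t)=v\big)=\mathbb P_v\big(\dot\gamma_Y(-t)=w\big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
Part (1) is Corollary~\ref{cor:dim}, and (3) follows from (2) and \eqref{eq:mass}. We must show that $m_X=m_Y$.

Let $t\to\infty$ through values for which Proposition~\ref{prop:main} holds and Corollary~\ref{cor:ae} holds at $\pm t$. Set $e_t(\gamma)=(\dot\gamma_Y(-t/2),\dot\gamma_X(t/2))$. Let $\G_t$ be the set of lines for which this is a pair $(w,v)\in SY\times SX$ with $w\tight{t}v$. By flow invariance and Corollary~\ref{cor:ae}, the measure of $(\G\setminus\G_t)/\Gamma$ tends to zero, both for $m_Y$ and for $m_X$. By flow invariance, \eqref{eq:transport} and \eqref{eq:prob},
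\begin{equation}\label{eq:push}
\int_{\G_t/\Gamma}\varphi\circ e_t\,dm_Y=\int_{\G_t/\Gamma}\varphi\circ e_t\,dm_X
\end{equation}
for every bounded, invariant Borel function $\varphi$.

We claim that the fibers of $e_t$ shrink to points. Suppose that $\gamma_j\to\gamma$, $t_j\to\infty$ and $e_{t_j}(\gamma_j')=e_{t_j}(\gamma_j)$. Let $\eta_j$ be the backward endpoint of $\gamma_j'$. The ray from $\gamma_{j,Y}(0)$ to $\eta_j$ follows $\gamma_{j,Y}$ for time $t_j/2$, so $\eta_j\to\gamma^-$. In the same way, the forward endpoints converge to $\gamma^+$. Also $b_{\eta_j}(\gamma'_{j,Y}(0))=b_{\eta_j}(\gamma_{j,Y}(0))$. Hence $\gamma_j'\to\gamma$, as claimed.

Now let $f$ be continuous on the compact space $\G/\Gamma$, and let $\varphi_t$ be its maximum on each fiber of $e_t$. By the claim, $\sup_{\G_t}|\varphi_t\circ e_t-f|\to0$. Passing to the limit in \eqref{eq:push} gives $\int f\,dm_Y=\int f\,dm_X$.
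\end{proof}

The rest of this section proves Proposition~\ref{prop:main}.

\subsection{A generating function}

Define a matrix indexed by $S$ as follows: $A_t(a,b)=1$ if some line has velocity $a$ at time $0$ and velocity $b$ at time $t$, and $A_t(a,b)=0$ otherwise. Its four blocks are written $A_t^{XX}$, $A_t^{XY}$, $A_t^{YX}$ and $A_t^{YY}$, the first letter referring to the rows.

Call a real, $\Gamma$-invariant Borel matrix \emph{admissible} if its support is a measure-preserving relation and almost every row and column has finitely many nonzero entries. Modulo null sets, the admissible matrices form an algebra. By \S\ref{sec:liouville}, $A_t^{XX}$ and $A_t^{YY}$ are admissible for every $t$. Here we use that, for fixed $t$, almost no vector has a billiard path with a collision at time exactly $t$.

\begin{lemma}\label{lem:admissible}
For almost every $t>0$, the matrices $A_t^{YX}$ and $A_t^{XY}$ are admissible.
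\end{lemma}

\begin{proof}
Let $\K\subset Y^\circ\times X^\circ$ consist of the pairs $(y,x)=(\gamma_Y(0),\gamma_X(t))$, where $\gamma$ is a line which is tight from $\gamma_Y(\rho)$ to $\gamma_X(t-\rho)$ for some $\rho>0$. Then $t=D(y,x)>0$, and $\rho$ may be decreased at will. By the triangle inequality,
\begin{align*}
D(y',x')&\le t-2\rho+d(y',\gamma_Y(\rho))+d(x',\gamma_X(t-\rho)),\\
D(y',x')&\ge t+2\rho-d(y',\gamma_Y(-\rho))-d(x',\gamma_X(t+\rho)).
\end{align*}
For small $\rho$, both right sides are smooth near $(y,x)$ and equal $t$ there. Identify vectors with covectors, and put $w=\dot\gamma_Y(0)$ and $v=\dot\gamma_X(t)$. Then $D$ is differentiable at $\zeta=(y,x)$, with differential $(-w,v)$, and in coordinates
\[
|D(\zeta')-D(\zeta)-dD_\zeta(\zeta'-\zeta)|\le C|\zeta'-\zeta|^2
\]
for all nearby $\zeta'$. (This way of obtaining regularity is familiar from weak KAM theory \cite{Fat03}.)

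The set $\K$ is a countable union of compact sets on which $\rho$, $C$ and the size of the neighborhood are uniform. On such a set $dD$ is Lipschitz, as one sees by comparing the expansions at $\zeta_1$ and $\zeta_2$ on the ball of radius $|\zeta_1-\zeta_2|$ about $\zeta_1$. By Whitney's extension theorem \cite[Chapter VI]{Ste70}, $\frac12D^2$ agrees there to first order with a $C^{1,1}$ function $\Psi$.

Consider the two maps from $\K$ to the cotangent bundles given by
\[
(y,x)\mapsto tw=(y,-\partial_y\Psi),\qquad (y,x)\mapsto tv=(x,\partial_x\Psi).
\]
In canonical coordinates, their Jacobians are $|\det\partial_x\partial_y\Psi|$ and $|\det\partial_y\partial_x\Psi|$. These agree almost everywhere. The canonical volume is $t^{n-1}dt\,d\lambda$ in both bundles. Let $\K_t\subset SY\times SX$ be the set of pairs $(w,v)$ arising from points of $\K$ with $D=t$. The area formula, applied to both maps and to the function $t^{1-n}f$, gives
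\[
\int_0^\infty\!\!\int\sum_{v:(w,v)\in\K_t}f\,d\lambda(w)\,dt=\int_0^\infty\!\!\int\sum_{w:(w,v)\in\K_t}f\,d\lambda(v)\,dt
\]
for every Borel $f\ge0$ on $\K$. The two sides define the same $\sigma$-finite measure. By uniqueness of its disintegration over $t$, the relation $\K_t$ is measure-preserving for almost every $t$.

Choose $T_j\to\infty$ so that each $\K_{T_j}$ is measure-preserving and Corollary~\ref{cor:ae} holds at each $T_j$. For almost every $w$, the vector obtained by flowing $w$ for a small rational time $\rho$ is $T$-tight for some $T$. So for large $j$, every line with $\dot\gamma_Y(0)=w$ satisfies $(w,\dot\gamma_X(T_j))\in\K_{T_j}$. Thus, outside a null set of rows, the support of $A_t^{YX}$ lies in the union over $j$ of the compositions of $\K_{T_j}$ with the support of $A^{XX}_{t-T_j}$. This union is measure-preserving.

By symmetry, the support of $A_t^{YX}$ is also measure-preserving outside a null set of columns. On the remaining entries, both sides of \eqref{eq:transport} vanish. Finally, for almost every $t$, almost every row and column is finite by Corollary~\ref{cor:ae}. The same proof applies to $A_t^{XY}$.
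\end{proof}

\subsection{Inverting the branching flow}

\begin{lemma}\label{lem:inverse}
For $t>0$, the matrix $A_t^{YY}$ has an admissible two-sided inverse $B_t^Y$, indexed by $SY$. For almost every pair with $A_t^{YY}(w,w')=1$,
\[
B_t^Y(w',w)=\mathbb P_w\big(\dot\gamma_Y(t)=w'\big)=\mathbb P_{w'}\big(\dot\gamma_Y(-t)=w\big).
\]
\end{lemma}

\begin{proof}
Give a collision the weight $\frac1{q-1}-1$ if the path is reflected, and $\frac1{q-1}$ otherwise. The weight of a billiard path is the product of the weights of its collisions. Let $B_t^Y(w',w)$ be the total weight of the billiard paths of length $t$ from $w$ to $w'$. By \S\ref{sec:liouville}, this matrix is admissible.

Fix a generic $w_0$, and put $f_s(w)=A_s^{YY}(w_0,w)$. Along a billiard path $\beta$, the number $f_s(\dot\beta(s))$ is constant between collisions. At a collision, let $\alpha_1,\dots,\alpha_q$ be its values on the $q$ incoming segments with the given tangential velocity, and let $\alpha'_1,\dots,\alpha'_q$ be its values on the outgoing ones. By (G3) and uniqueness of geodesics, $\alpha'_j=\sum_{i\ne j}\alpha_i$. Since $q\ge2$, this system can be solved:
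\[
\alpha_i=\frac1{q-1}\sum_j\alpha'_j-\alpha'_i .
\]
Apply this formula at every collision in the finite tree of billiard paths of length $t$ starting from $w$. We obtain $f_0(w)=\sum_{w'}f_t(w')B_t^Y(w',w)$, that is, $A_t^{YY}B_t^Y=I$. Reversing time gives $B_t^YA_t^{YY}=I$.

If $A_t^{YY}(w,w')=1$, the two base points are at distance $t$. So the only billiard path of length $t$ between them is the geodesic, whose weight is $\prod(q-1)^{-1}$.
\end{proof}

We define $B_t^X$ in the same way.

\subsection{A rank lemma}

For an invariant Borel set $Z\subset S$, let $\one_Z$ be the diagonal matrix given by its indicator function. The next lemma expresses the faithfulness of the von Neumann rank of a measured equivalence relation (cf.\ \cite{FM77,Tho08}). We include a proof.

\begin{lemma}\label{lem:rank}
Let $L$ be admissible. Suppose that for every $\epsilon>0$ we can write $L=P\one_ZQ$, with $P$ and $Q$ admissible and $\lambda(Z/\Gamma)<\epsilon$. Then $L=0$ almost everywhere.
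\end{lemma}

\begin{proof}
For an admissible matrix $R$, let $\Pi_R$ be the orthogonal projection of $\ell^2(S)$ onto the closed span of the rows of $R$. Let $n(b)$ be the number of nonzero entries in column $b$. Divide each nonzero row $a$ by $\sum_b|R(a,b)|\,n(b)$. This does not change $\Pi_R$. All absolute row and column sums of the new matrix $R_1$ are at most one, so $\|R_1\|\le1$ by Schur's test.

The partial isometry in the polar decomposition of $R_1$ is the strong limit
\[
U=\lim_{k\to\infty}R_1(R_1^*R_1+1/k)^{-1/2}.
\]
By polynomial approximation, its entries are Borel and $\Gamma$-invariant. They are supported on the equivalence relation generated by the support of $R$, which is measure-preserving. Since $U^*U=\Pi_R$, equation \eqref{eq:transport} gives
\[
\rk R:=\int_{S/\Gamma}\Pi_R(b,b)\,d\lambda(b)=\int_{S/\Gamma}\sum_bU(a,b)^2\,d\lambda(a).
\]
Each row of $U$ has norm at most one, and vanishes if the same row of $R$ does. Hence $\rk(\one_ZQ)\le\lambda(Z/\Gamma)$.

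The rows of $L=P\one_ZQ$ are finite combinations of rows of $\one_ZQ$, so $\rk L\le\rk(\one_ZQ)$. Therefore $\rk L=0$. Then $\Pi_L(b,b)=0$ for almost every $b$, and column $b$ of $L$ vanishes for each such $b$.
\end{proof}

\subsection{Comparing the branching probabilities}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Call $t>0$ \emph{good} if Lemma~\ref{lem:admissible} holds at $t$ and Corollary~\ref{cor:ae} holds at $\pm t$. Fix a good $t$. The relation $w\tight{t}v$ lies in the support of $A_t^{YX}$, so it is measure-preserving. For good $s$, set
\[
E_s=\{v\in SX: v\text{ is $s$-tight}\},\qquad F_s=\{w\in SY:-w\text{ is $s$-tight}\}.
\]
We first note that, for every $r\ge0$,
\begin{equation}\label{eq:factor}
A_s^{XY}A_r^{YY}=A_{s+r}^{XY}\ \text{ in the rows of }E_s,\qquad
A_r^{XX}A_s^{XY}=A_{s+r}^{XY}\ \text{ in the columns of }F_s .
\end{equation}
Indeed, for $v\in E_s$, the $(v,w')$ entry of the first product counts the $w\in SY$ with $v\tight{s}w\tight{r}w'$. By Lemma~\ref{lem:compose} there is at most one such $w$, and there is none unless $A^{XY}_{s+r}(v,w')=1$. Conversely, a line witnessing $A^{XY}_{s+r}(v,w')=1$ provides $w=\dot\gamma_Y(s)$, which lies in $SY$ for almost every $v$ because $s$ is good. The second identity follows by symmetry. In the same way, $A_r^{YY}A_{r'}^{YY}=A_{r+r'}^{YY}$ for $r,r'\ge0$, and likewise in $X$.

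Now consider the admissible matrix
\[
\Delta_s=A_s^{XY}B_{t+s}^Y-B_{t+s}^XA_s^{XY}.
\]
Fix a good $s_0$, and let $s\ge s_0$ be good. By \eqref{eq:factor}, in the rows of $E_{s_0}$ the first term equals
\[
A_{s_0}^{XY}A_{s-s_0}^{YY}B^Y_{t+s}=A_{s_0}^{XY}B_{t+s_0}^Y .
\]
Similarly, the second term is independent of $s$ in the columns of $F_{s_0}$. So the matrix $L=\one_{E_{s_0}}\Delta_s\one_{F_{s_0}}$ does not depend on $s$.

On the other hand, $\Delta_s=B_{t+s}^X\,C\,B_{t+s}^Y$, where
\[
C=A_{t+s}^{XX}A_s^{XY}-A_s^{XY}A_{t+s}^{YY}.
\]
By \eqref{eq:factor}, $C$ vanishes on $E_s\times F_s$. Put $Z_X=SX\setminus E_s$, $Z_Y=SY\setminus F_s$ and $Z=Z_X\cup Z_Y$. The rows of $C$ lie in $SX$ and its columns in $SY$, so
\[
C=\one_{Z_X}C+\one_{E_s}C\one_{Z_Y}=(\one_{Z_X}+\one_{E_s}C)\,\one_Z\,(C+\one_{Z_Y}).
\]
By Corollary~\ref{cor:ae}, $\lambda(Z/\Gamma)\to0$ as $s\to\infty$. Lemma~\ref{lem:rank} now shows that $L=0$. Thus $\Delta_s$ vanishes almost everywhere on $E_s\times F_s$, for every good $s$.

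It remains to identify its entries. Almost every pair $w\tight{t}v$ has $v\in E_s$ and $w\in F_s$ for some $s$ in a fixed unbounded sequence of good times. By Lemma~\ref{lem:compose}, a line with $\dot\gamma_Y(0)=w$ has $\dot\gamma_X(t)=v$ if and only if its velocity $w'=\dot\gamma_Y(t+s)$ satisfies $A_s^{XY}(v,w')=1$. Moreover, every $w'$ with $A_s^{XY}(v,w')=1$ has $A_{t+s}^{YY}(w,w')=1$. Lemma~\ref{lem:inverse} therefore gives
\[
\mathbb P_w\big(\dot\gamma_X(t)=v\big)=\sum_{w'}A_s^{XY}(v,w')\,B_{t+s}^Y(w',w).
\]
Symmetrically,
\[
\mathbb P_v\big(\dot\gamma_Y(-t)=w\big)=\sum_{v'}B_{t+s}^X(v,v')\,A_s^{XY}(v',w).
\]
The difference is $\Delta_s(v,w)=0$, which proves \eqref{eq:prob}.
\end{proof}

\section{Volume and rigidity}\label{sec:rigidity}

\subsection{Locally symmetric spaces}

We use the following inequality of Besson, Courtois and Gallot. Its proof for the Cayley hyperbolic plane was completed by Ruan.

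\begin{theorem}[\cite{BCG95,Rua24}]\label{thm:bcg}
Let $X$ be a negatively curved symmetric space of dimension $n\ge3$ and volume entropy $h$. Let $\nu$ be a probability measure on its boundary with positive continuous density. At any point of $X$, the forms $H=\int db_\xi\otimes db_\xi\,d\nu$ and $K=\int\operatorname{Hess}b_\xi\,d\nu$ satisfy
\[
\frac{\sqrt{\det H}}{\det K}\le\Big(\frac{\sqrt n}{h}\Big)^n .
\]
Equality forces $H=\frac1nI$ and $K=\frac hnI$.
\end{theorem}

\begin{proof}[Proof of the Rigidity Corollary]
Let $\nu_o$ be the visual measure at $o\in X$. For $y\in Y$, let $\nu_y$ be the probability measure proportional to $e^{-hb_\xi(y)}\nu_o$. Let $F(y)\in X$ be the unique minimum point of the proper function $\int b_\xi\,d\nu_y$, whose Hessian is positive definite. The map $F$ is locally Lipschitz, and it is equivariant by Lemma~\ref{lem:normalize}.

On $Y^\circ$, each $b_\xi$ has a unit gradient, which depends continuously on the point and on $\xi$. By the implicit function theorem, $F$ is $C^1$ there, and
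\[
K\,dF=hJ,\qquad J=\int\nabla b_\xi(F(y))\otimes\nabla b_\xi(y)\,d\nu_y .
\]
The form $H'=\int db_\xi(y)\otimes db_\xi(y)\,d\nu_y$ has trace one, and $\dim Y=n$ by the Main Theorem. So $\det H'\le n^{-n}$. By the Cauchy--Schwarz inequality, $J=H^{1/2}O(H')^{1/2}$ with $\|O\|\le1$. Theorem~\ref{thm:bcg} now gives $|\det dF|\le1$.

The induced map $N\to M$ is a homotopy equivalence, so it is onto, as it is surjective on $H_n(\,\cdot\,;\mathbb Z/2)$. The image of the $(n-1)$-skeleton is null. Since $\Vol(N)=\Vol(M)$, we must have $|\det dF|=1$ throughout $Y^\circ$. Hence $H=\frac1nI$, $H'=\frac1nI$, the map $O$ is orthogonal, and $dF=O$. Consequently
\[
\int\big|\nabla b_\xi(F(y))-O\,\nabla b_\xi(y)\big|^2d\nu_y=2-2\operatorname{tr}(O^*J)=0 .
\]
So $b_\xi\circ F-b_\xi$ is locally constant on $Y^\circ$, for every $\xi$.

Let $Y_0$ be a component of the union of the closed $n$-cells of $Y$. Each function $b_\xi\circ F-b_\xi$ is constant on $Y_0$. Since $D$ is the distance in each space, $F$ embeds $Y_0$ isometrically. Choose $y\in Y_0\cap Y^\circ$ at which almost every direction is generic. The geodesics in these directions lie in $Y_0$, and their images are dense in $X$. As $Y_0$ is complete, $F(Y_0)=X$.

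Thus $Y_0$ is a closed convex subset of $Y$. Because $F$ is a quasi-isometry, its boundary at infinity is all of $\partial$. So $Y_0$ contains every complete geodesic, and $Y_0=Y$. Hence $F$ is an equivariant isometry.
\end{proof}

\subsection{Inequalities of marked length spectra}

\begin{proposition}\label{prop:example}
For every $C>0$, there are negatively curved Riemannian complexes $M$ and $N$, both unions of $2$-cells, and an isomorphism of fundamental groups for which $\Len_M\le\Len_N$ but $\Vol(M)>C\Vol(N)$.
\end{proposition}

\begin{proof}
Fix a closed hyperbolic surface. It contains embedded geodesic arcs of every length $\ell\ge1$. Rescale distances by $1/\ell$, and take three copies $R_1,R_2,R_3$ of the result, with unit arcs $I_1,I_2,I_3$. Form $N$ by identifying the end of $I_1$ with the start of $I_2$, and the end of $I_2$ with the start of $I_3$. Form $M$ by gluing the three arcs, in order, to the sides of an equilateral hyperbolic triangle $T$ of side one.

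After subdivision into geodesic triangles, both spaces are Riemannian complexes. The gluings are locally along convex sets, so both are locally CAT($-1$) \cite[II.11]{BH99}. The link of $M$ at a corner of $T$ consists of two circles of length $2\pi$ joined by an arc. Along a side of $T$, it consists of three arcs of length $\pi$ with common endpoints. All other links, in either space, are one or two circles of length $2\pi$. In every case each direction has another at distance at least $\pi$, so geodesics extend.

The natural map $N\to M$ is $1$-Lipschitz. It is a homotopy equivalence, since it becomes a homeomorphism after collapsing the contractible subcomplexes $I_1\cup I_2\cup I_3\subset N$ and $T\subset M$. Hence $\Len_M\le\Len_N$. But $\Vol(M)\ge\Vol(T)$, while $\Vol(N)\to0$ as $\ell\to\infty$.
\end{proof}

These two complexes are not homeomorphic, so the example does not bear on the corresponding question for two metrics on one closed manifold.

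\end{document}
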